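\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\K{\mathcal{K}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\PS}{\mathring{P}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\allowdisplaybreaks

\begin{document}
\title{\bf Obata theorems for the $Q$-curvatures of order $n$ and $n+1$ and reverse Sobolev inequalities under a Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\small{\bf Abstract:} Obata proved that an Einstein metric, other than the round sphere, is up to scaling the only metric of constant scalar curvature in its conformal class. V\'etois (Potential Anal., 2024) proved the analogue for the fourth order $Q$-curvature of positive Einstein manifolds. We prove it for Branson's critical $Q$-curvature in every even dimension $n$, and for the $Q$-curvature of order $n+1$ in every odd dimension $n$. Both results are cases of a Liouville theorem for operators of order $2\gamma\in[n,n+2)$ on closed manifolds with $\Ric\geq (n-1)g$. Following Gong, Yang and Zhang, we use that these operators have only one nonpositive direction and work with their inverses. In addition, we obtain sharp reverse Sobolev and Beckner--Onofri inequalities on all such manifolds, with explicit remainder terms.

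\medskip
\noindent{\bf 2020 MSC:} 53C18, 53C21 (58J05, 46E35, 35B53)}

\section{Introduction}

The GJMS operator $P_{2k}$ of a Riemannian manifold $(M^n,g)$ is a conformally covariant operator with leading part $(-\Delta)^k$ (see \cite{GJMS}). It exists for all $k$ if $n$ is odd, and for $k\leq\frac n2$ if $n$ is even. It comes with a curvature $Q_{2k}$ (see Branson \cite{Branson}), which transforms as follows:
\begin{align}
P^g_{n}w+Q^g_{n}&=Q^{\hat g}_{n}\,e^{nw}&&\text{for}\quad \hat g=e^{2w}g,\quad 2k=n;\label{Qcrit}\\
P^g_{2k}u&=\frac{n-2k}{2}\,Q^{\hat g}_{2k}\,u^{\frac{n+2k}{n-2k}}&&\text{for}\quad \hat g=u^{\frac{4}{n-2k}}g,\quad 2k\neq n.\label{Qnoncrit}
\end{align}
If $\Ric=(n-1)g$, then by Gover \cite{Gover} and Fefferman and Graham \cite{FG},
\begin{align}\label{product}
P_{2k}=\prod_{j=1}^k\left(-\Delta+\Big(\frac n2+j-1\Big)\Big(\frac n2-j\Big)\right),
\end{align}
and $Q_{2k}$ is the same constant as on the unit sphere $\S^n$. In particular, $Q_n=(n-1)!$ for even $n$.

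The uniqueness problem asks whether the conformal class of such a metric contains other metrics of constant $Q_{2k}$-curvature. On $\S^n$ these are the multiples of $\varphi^*g$ with $\varphi$ a conformal transformation, as was shown by the methods of moving planes and spheres (see \cite{ChangYang,WeiXu,Li}). A general Einstein manifold has no symmetries on which to run these methods. The case $k=1$ was settled by Obata \cite{Obata} (see also \cite{GS,BVV}), and the case $k=2$ about fifty years later by V\'etois \cite{Vetois} (see also Case \cite{Case} and Li and Wei \cite{LiWei}). We recall their results.

\begin{thmA}
Let $(M^n,g)$ be a closed Einstein manifold of positive scalar curvature which is not a round sphere. Let $k=1$, or let $k=2$ and $n\geq3$. Then every metric conformal to $g$ with constant $Q_{2k}$-curvature is a constant multiple of $g$.
\end{thmA}

Both proofs rest on integral identities found by explicit tensor computations, and these grow rapidly with $k$. For Branson's critical curvature $Q_n$, Theorem A covers only $n=2$ and $n=4$. To our knowledge, the problem has remained open in all higher even dimensions. Our main result solves it, together with the first problem of order larger than $n$ in each odd dimension.

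\begin{thm}\label{Obata}
Let $(M^n,g)$, $n\geq2$, be a closed connected Einstein manifold of positive scalar curvature. Let $2k=n$ if $n$ is even and $2k=n+1$ if $n$ is odd. If $\hat g$ is conformal to $g$ and has constant $Q_{2k}$-curvature, then $\hat g$ is Einstein. More precisely, either $\hat g=cg$, or $(M,g)$ is a round sphere and $\hat g=c\varphi^*g$ for a conformal transformation $\varphi$. Here $c>0$ is a constant.
\end{thm}

The proof needs only a lower bound for the Ricci curvature, and it works for fractional orders. From now on we use the following conventions:
\begin{itemize}
\item $(M^n,g)$ is closed and connected, $n\geq2$ and $\Ric\geq(n-1)g$.
\item Volumes, norms and the inner product $\langle\cdot,\cdot\rangle$ refer to the normalized volume measure. We write $\fint$ for the corresponding integral, and $\bar f=\fint f$.
\item We define, by the spectral theorem,
\begin{align*}
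P_{2\gamma}=\frac{\Gamma\left(B+\frac12+\gamma\right)}{\Gamma\left(B+\frac12-\gamma\right)},\qquad B=\sqrt{-\Delta+\frac{(n-1)^2}{4}}.
\end{align*}
For $\gamma=k\in\mathbb N$ this is the product in \eqref{product}. The same operator on $\S^n$ is denoted by $\PS_{2\gamma}$.
\item We write $\gamma=\frac n2+\sigma$ with $0\leq\sigma<1$. The eigenvalue of $\PS_{2\gamma}$ on spherical harmonics of degree $l$ is
\begin{align*}
\lambda_l=\frac{\Gamma(l+n+\sigma)}{\Gamma(l-\sigma)}.
\end{align*}
Thus $P_{2\gamma}1=\lambda_0$, where $\lambda_0=0$ for $\sigma=0$ and $\lambda_0<0$ for $\sigma>0$.
\item If $M$ has diameter $d$, we set
\begin{align*}
\beta=\left(\frac{\int_0^{\pi/2}\cos^{n-1}t\,\ud t}{\int_0^{d/2}\cos^{n-1}t\,\ud t}\right)^{\frac1n}.
\end{align*}
By the theorems of Myers and Cheng \cite{Cheng}, $\beta\geq1$, with equality only if $M$ is isometric to $\S^n$.
\item $J_\varphi=|\det\ud\varphi|$ is the Jacobian of a conformal transformation $\varphi$ of $\S^n$.
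\end{itemize}

\begin{thm}\label{Liouville}
Let $(M^n,g)$ be as above.
\begin{itemize}
\item[(1)] Let $\gamma\in\left(\frac n2,\frac n2+1\right)$ and $0<q\leq\frac{n+2\gamma}{2\gamma-n}$. If $0<u\in C^\infty(M)$ solves
\begin{align}\label{eq1}
P_{2\gamma}u=\lambda_0u^{-q},
\end{align}
then $u\equiv1$, unless $M=\S^n$, $q=\frac{n+2\gamma}{2\gamma-n}$ and $u=J_\varphi^{\frac{n-2\gamma}{2n}}$ for some $\varphi$.
\item[(2)] Let $\gamma=\frac n2$ and $0<\Lambda\leq(n-1)!$. If $w\in C^\infty(M)$ solves
\begin{align}\label{eq2}
P_nw+\Lambda=\Lambda e^{nw},
\end{align}
then $w\equiv0$, unless $M=\S^n$, $\Lambda=(n-1)!$ and $w=\frac1n\log J_\varphi$ for some $\varphi$.
\end{itemize}
\end{thm}

At the largest values of $q$ and $\Lambda$, these are the Euler--Lagrange equations of the reverse Sobolev and the Beckner--Onofri inequalities. On $\S^n$, the reverse Sobolev inequality was proved by Yang and Zhu \cite{YangZhu} and Hang and Yang \cite{HangYang} for $n=3$ and $\gamma=2$, by Hang \cite{Hang} for odd $n$ and $2\gamma\in\{n+1,n+3\}$, and by Frank, K\"onig and Tang \cite{FKT} for fractional orders. Its stability on $\S^n$ was studied in \cite{GYZ,Konig}. We shall use two inequalities on the sphere, the reverse Hardy--Littlewood--Sobolev (HLS) inequality of Dou and Zhu \cite{DouZhu} and Beckner's inequality \cite{Beckner}.

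\begin{thmB}
If $\gamma\in\left(\frac n2,\frac n2+1\right)$, then for every continuous $\phi>0$ on $\S^n$,
\begin{align}\label{rHLS}
\langle\phi,\PS_{2\gamma}^{-1}\phi\rangle\leq\lambda_0^{-1}\|\phi\|^2_{L^{\frac{2n}{n+2\gamma}}}.
\end{align}
If $\gamma=\frac n2$, then for every $u\in H^{\frac n2}(\S^n)$,
\begin{align}\label{BO}
\log\fint e^{u-\bar u}\leq\frac{1}{2\,n!}\langle u,\PS_nu\rangle.
\end{align}
\end{thmB}

Our last result carries the reverse Sobolev and Beckner--Onofri inequalities over to $M$, with a gain that is explicit in the diameter.

\begin{thm}\label{Sobolev}
Let $(M^n,g)$ be as above.
\begin{itemize}
\item[(1)] If $\gamma\in\left(\frac n2,\frac n2+1\right)$ and $0<u\in H^\gamma(M)$ is continuous, then
\begin{align*}
\langle u,P_{2\gamma}u\rangle-\lambda_0\|u\|^2_{L^{\frac{2n}{n-2\gamma}}}\geq(1-\beta^{-2})\,\langle u-\bar u,P_{2\gamma}(u-\bar u)\rangle\geq0.
\end{align*}
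\item[(2)] If $u\in H^{\frac n2}(M)$, then
\begin{align*}
\frac{1}{2\,n!}\langle u,P_nu\rangle-\log\fint e^{u-\bar u}\geq\frac{1-\beta^{-2}}{2\,n!}\langle u,P_nu\rangle\geq0.
\end{align*}
\end{itemize}
Both left-hand sides vanish for constant $u$. If $M\neq\S^n$, they vanish only for constant $u$.
\end{thm}

Our starting point is the paper of Gong, Yang and Zhang \cite{GYZ}. They observed that for $\gamma\in(\frac n2,\frac n2+1)$ the form of $\PS_{2\gamma}$ has a single negative direction. One can therefore prove an inequality for $\PS_{2\gamma}^{-1}$ and return to $\PS_{2\gamma}$ by a reversed Cauchy--Schwarz inequality. This is well suited to manifolds, because $P_{2\gamma}^{-1}$, unlike $P_{2\gamma}$, behaves well under symmetrization. Moreover, the nonpositive direction lies in a single second order factor of $P_{2\gamma}$. Its sign improves the usual comparison of integrals to a pointwise comparison of derivatives (Proposition \ref{Key}), which is what a Kazdan--Warner identity requires. On $\S^n$ we finish with the linear center of mass condition of Hang \cite{Hang}, which is also used in \cite{GYZ}.

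The comparison method is due to Talenti \cite{Talenti}, and its version for the heat equation on manifolds to B\'erard and Gallot \cite{BG}. For second order equations in two dimensions, the idea of combining an isoperimetric inequality with a Pohozaev identity appears in Lions \cite{Lions}, Chanillo and Kiessling \cite{CK}, and Lin and Lucia \cite{LinLucia}.

\begin{rem}
We do not treat the uniqueness problem for $3\leq k<\frac n2$ or for $2k\geq n+3$. The condition $\gamma\geq\frac n2$ is used in Proposition \ref{Key} and in \eqref{three terms}, and the condition $\gamma<\frac n2+1$ in Lemma \ref{MP}.
\end{rem}

Section \ref{Sec2} collects the facts on rearrangement and on the sphere that we need. In Section \ref{Sec3} we establish the comparison principle and prove Theorem \ref{Sobolev}. In Section \ref{Sec4} we prove Theorem \ref{Liouville}, and then deduce Theorem \ref{Obata}.

\section{Preliminaries}\label{Sec2}

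\subsection{Symmetric rearrangement}

Let $x=\xi_{n+1}$ be the last coordinate on $\S^n$. We call a function of $x$ \emph{zonal}, and a nondecreasing function of $x$ \emph{monotone}. Let $C_s$ be the cap of measure $s\in[0,1]$ centered at the north pole, and let $I(s)=|\partial C_s|/|\S^n|$. We also regard a zonal function $\phi$ as a function of $s$, and set
\begin{align*}
[\phi](s)=\int_0^s\phi(t)\,\ud t,
\end{align*}
which is the integral of $\phi$ over $C_s$ in the normalized measure. Then $|\nabla\phi|=I\,|[\phi]''|$, and $\phi$ is monotone if and only if $[\phi]$ is concave. For zonal $v\in C^2(\S^n)$, the divergence theorem gives
\begin{align}\label{flux}
[-\Delta v]=-I^2[v]''.
\end{align}
In particular, $Z=[x]$ is positive on $(0,1)$, vanishes at $0$ and $1$, and satisfies $-I^2Z''=nZ$.

For $f\in L^2(M)$, let $f^*$ be the monotone function on $\S^n$ with the same distribution as $f$. We use the following facts (see \cite{Baernstein,Berard}).
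\begin{itemize}
\item $[f^*](s)$ is the largest integral of $f$ over a set of measure $s$. Hence it is a sublinear and continuous function of $f\in L^2(M)$.
\item The Hardy--Littlewood inequality: $\langle f,h\rangle\leq\langle f^*,h^*\rangle$.
\item Chebyshev's inequality: two monotone functions have nonnegative covariance, on $\S^n$ or on any cap. It vanishes only if one of them is constant there.
\item The isoperimetric inequality of B\'erard, Besson and Gallot \cite{BBG}, which refines that of L\'evy and Gromov: a smooth domain $\Omega\subset M$ of measure $s$ satisfies $|\partial\Omega|/|M|\geq\beta I(s)$. Consequently, if $w$ is Lipschitz on $M$, then $w^*$ is Lipschitz on $\S^n$ and
\begin{align}\label{PSz}
\beta^2\fint_{\S^n}|\nabla w^*|^2\leq\fint_M|\nabla w|^2.
\end{align}
\end{itemize}
For zonal $\phi$, we write $f\prec\phi$ if $[f^*]\leq[\phi]$ on $[0,1]$ and $\bar f=\bar\phi$. This relation is preserved by sums, positive multiples and $L^2$ limits.

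The next lemma is Talenti's inequality in the form that we need.

\begin{lem}\label{Talenti}
Let $b\in\R$ and let $w,h\in C^\infty(M)$ satisfy $-\Delta w+bw=h$. Then $W=[w^*]$ and $H=[h^*]$ satisfy
\begin{align*}
-\beta^2I^2W''+bW\leq H\qquad\text{a.e. in }(0,1).
\end{align*}
\end{lem}
\begin{proof}
Let $E(t)=\fint_M 1_{\{w>t\}}(-\Delta w)$. For $t_2<t_1$, the truncation $T=\min\{\max\{w,t_2\},t_1\}$ satisfies
\begin{align}\label{trunc}
\fint|\nabla T|^2=\fint T(-\Delta w)=\int_{t_2}^{t_1}E(t)\,\ud t.
\end{align}
So $E\geq0$ a.e. Taking one-sided limits, we see that $-\Delta w$ has nonnegative integral over every set $A$ of the form $\{w>t\}$ or $\{w\geq t\}$. If $A$ has measure $s$, then
\begin{align}\label{level}
0\leq\fint 1_A(-\Delta w)\leq H(s)-bW(s).
\end{align}
Between the measures of $\{w>t\}$ and $\{w\geq t\}$, the function $W$ is affine and $H$ is concave. Hence $H-bW\geq0$ on all of $[0,1]$. This proves the lemma at the points where $W''=0$.

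Now take $t_i=w^*(s_i)$ with $s_1<s_2$, and apply \eqref{PSz} to $T$. By \eqref{trunc} and the substitution $t=w^*(s)$,
\begin{align*}
\beta^2\int_{s_1}^{s_2}I^2(W'')^2\,\ud s\leq\int_{s_1}^{s_2}E(w^*(s))\,(-W''(s))\,\ud s.
\end{align*}
Therefore $-\beta^2I^2W''\leq E(w^*)$ at almost every point where $W''<0$. At such a point $s$, the set $\{w>w^*(s)\}$ has measure exactly $s$, and \eqref{level} completes the proof.
\end{proof}

\begin{lem}\label{MP}
Let $b>-n$. Suppose that $D\in C^1[0,1]$, that $D'$ is absolutely continuous, and that $D(0)=D(1)=0$. If $-I^2D''+bD\geq0$ a.e., then $D\geq0$.
\end{lem}
\begin{proof}
Suppose that $(s_1,s_2)$ is a component of $\{D<0\}$. Then $D(s_i)=0$ and $D'(s_1)\leq0\leq D'(s_2)$. We multiply the inequality by $Z/I^2=-Z''/n$, which is integrable, and integrate by parts twice:
\begin{align*}
0\leq D'(s_1)Z(s_1)-D'(s_2)Z(s_2)+(n+b)\int_{s_1}^{s_2}\frac{DZ}{I^2}\,\ud s.
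\end{align*}
The right-hand side is negative, which is a contradiction.
\end{proof}

\subsection{Kazdan--Warner identity}

For a conformal transformation $\varphi$ of $\S^n$, the operator $\PS_{2\gamma}$ satisfies (see \cite{Branson,Beckner,FKT})
\begin{align}\label{cov}
\PS_{2\gamma}\big(J_\varphi^{-\frac\sigma n}\,v\circ\varphi\big)=J_\varphi^{1+\frac\sigma n}\,(\PS_{2\gamma}v)\circ\varphi,\qquad \PS_n\log J_\varphi=n!\,(J_\varphi-1).
\end{align}
The field $\nabla x$ is conformal and has divergence $-nx$. Thus
\begin{align}\label{ibp}
\fint\nabla x\cdot\nabla G=n\fint xG\qquad\text{for Lipschitz }G,
\end{align}
and the derivative of $J_\varphi^{-\sigma/n}\,v\circ\varphi$ along the flow of $\nabla x$ is
\begin{align*}
\K v=\nabla x\cdot\nabla v+\sigma xv.
\end{align*}
The following identity of Kazdan--Warner type \cite{KW} is well known.

\begin{lem}\label{KWlem}
For every $v\in H^{2\gamma}(\S^n)$ we have $\langle\PS_{2\gamma}v,\K v\rangle=0$.
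\end{lem}
\begin{proof}
By density, we may assume that $v=\sum_lY_l$ is a finite sum of spherical harmonics. The product $xY_l$ has two components $(xY_l)_\pm$, of degrees $l\pm1$. From $2\nabla x\cdot\nabla Y_l=\Delta(xY_l)-x\Delta Y_l-Y_l\Delta x$ we get
\begin{align*}
\K Y_l=(\sigma-l)(xY_l)_++(l+n-1+\sigma)(xY_l)_-.
\end{align*}
Hence
\begin{align*}
\langle\PS_{2\gamma}v,\K v\rangle=\sum_l\big((\sigma-l)\lambda_{l+1}+(l+n+\sigma)\lambda_l\big)\langle xY_l,Y_{l+1}\rangle,
\end{align*}
and each coefficient vanishes by the formula for $\lambda_l$.
\end{proof}

\section{The sharp inequalities}\label{Sec3}

\subsection{Comparison of the inverse operators}

Let $\alpha=\gamma-1\in\left[0,\frac n2\right)$. The functional equation of the Gamma function gives
\begin{align}\label{factor}
P_{2\gamma}=(-\Delta-a)P_{2\alpha},\qquad a=\sigma(n-1+\sigma)\in[0,n).
\end{align}
The operator $P_{2\alpha}$ is positive definite, since $B+\frac12-\alpha\geq\frac n2-\alpha>0$. By Lichnerowicz's theorem, the nonzero eigenvalues of $-\Delta$ are at least $n$. Therefore $P_{2\gamma}$ is positive definite on functions of mean zero, and the constants are its only nonpositive direction.

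We first treat the positive factor.

\begin{lem}\label{Heat}
For every $f\in C^\infty(M)$ we have $P_{2\alpha}^{-1}f\prec\PS_{2\alpha}^{-1}f^*$, and the right-hand side is a Lipschitz zonal function.
\end{lem}
\begin{proof}
\textbf{Step 1:} Resolvents. Let $b>0$, let $h\in C^\infty(M)$, and let $\psi$ be a Lipschitz zonal function with $h\prec\psi$. Put $w=(b-\Delta)^{-1}h$ on $M$ and $v=(b-\Delta)^{-1}\psi$ on $\S^n$. Then $v$ is zonal and of class $C^2$, and $\bar v=\bar w$. We have $\beta\geq1$ and $[w^*]''\leq0$. So Lemma \ref{Talenti} and \eqref{flux} show that $D=[v]-[w^*]$ satisfies
\begin{align*}
-I^2D''+bD\geq[\psi]-[h^*]\geq0.
\end{align*}
By Lemma \ref{MP}, $w\prec v$.

\textbf{Step 2:} The heat semigroup. We iterate Step 1, starting from $f\prec f^*$. Since $(1-\frac tN\Delta)^{-N}$ converges strongly to $e^{t\Delta}$ in $L^2$, we obtain $e^{t\Delta}f\prec e^{t\Delta}f^*$ for all $t>0$.

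\textbf{Step 3:} Subordination. For $\alpha=0$ the operator $P_{2\alpha}$ is the identity. For $\alpha>0$ we use
\begin{align*}
P_{2\alpha}^{-1}&=\frac{1}{\Gamma(2\alpha)}\int_0^\infty e^{-\tau B}e^{(\alpha-\frac12)\tau}(1-e^{-\tau})^{2\alpha-1}\,\ud\tau,\\
e^{-\tau B}&=\frac{\tau}{2\sqrt\pi}\int_0^\infty e^{-\frac{\tau^2}{4t}-\frac{(n-1)^2t}{4}}\,e^{t\Delta}\,t^{-\frac32}\,\ud t.
\end{align*}
Hence $P_{2\alpha}^{-1}=\int_0^\infty e^{t\Delta}\,\ud m(t)$ for a positive measure $m$ which depends only on $n$ and $\alpha$. Its total mass is $\Gamma(\frac n2-\alpha)/\Gamma(\frac n2+\alpha)<\infty$. The comparison now follows by integrating Step 2 against $m$. On $\S^n$, the operator $e^{t\Delta}$ is an average of rotations, so it does not increase Lipschitz constants. This gives the last assertion.
\end{proof}

The remaining factor $-\Delta-a$ has a nonpositive zero order term. This yields a comparison of derivatives, which is the main tool of the paper.

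\begin{pro}\label{Key}
Let $w,f\in C^\infty(M)$ satisfy $P_{2\gamma}w=f$. Let $v$ be the solution of
\begin{align}\label{sym}
\PS_{2\gamma}v=f^*\quad\text{on }\S^n,\qquad\bar v=\bar w.
\end{align}
Then $v\in C^2\cap H^{2\gamma}(\S^n)$ is zonal, and $v-\beta^2w^*$ is monotone. Moreover,
\begin{align}\label{energy}
\beta^2\langle f,w-\bar w\rangle\leq\langle f^*,v-\bar v\rangle.
\end{align}
\end{pro}
\begin{proof}
Since $\bar f=\lambda_0\bar w$ and $\lambda_l>0$ for $l\geq1$, problem \eqref{sym} has a unique solution, which is zonal and belongs to $H^{2\gamma}$. After subtracting the means, we may assume that $\bar f=\bar w=\bar v=0$.

Put $h=P_{2\alpha}^{-1}f$ and $\psi=\PS_{2\alpha}^{-1}f^*$. By \eqref{factor} and Lemma \ref{Heat},
\begin{align*}
-\Delta w-aw=h,\qquad-\Delta v-av=\psi,\qquad h\prec\psi.
\end{align*}
Since $\psi$ is Lipschitz, $v\in C^2$. Let $W=[w^*]$ and $V=[v]$. The function $W$ is concave and vanishes at $0$ and $1$, so $W\geq0$. Lemma \ref{Talenti} and \eqref{flux} give
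\begin{align*}
-\beta^2I^2W''-aW\leq[h^*]\leq[\psi]=-I^2V''-aV.
\end{align*}
Therefore $D=V-\beta^2W$ satisfies
\begin{align*}
-I^2D''-aD\geq a(\beta^2-1)W\geq0.
\end{align*}
Since $a<n$, Lemma \ref{MP} shows that $D\geq0$. Since $a\geq0$, it follows that $-I^2D''\geq aD\geq0$. Thus $D$ is concave, which means that $v-\beta^2w^*$ is monotone.

Finally, the Hardy--Littlewood and Chebyshev inequalities give
\begin{align*}
\beta^2\langle f,w\rangle\leq\beta^2\langle f^*,w^*\rangle\leq\langle f^*,v\rangle,
\end{align*}
which is \eqref{energy}.
\end{proof}

\subsection{First case: $\gamma\in\left(\frac n2,\frac n2+1\right)$}

We define a self-adjoint operator $T$ on $M$, and record its inverse:
\begin{align*}
Tu=\lambda_0\bar u+\beta^{-2}P_{2\gamma}(u-\bar u),\qquad T^{-1}f=\lambda_0^{-1}\bar f+\beta^2P_{2\gamma}^{-1}(f-\bar f).
\end{align*}
The following is the reversed Cauchy--Schwarz inequality of \cite[Lemma 3.1]{GYZ}, applied to $T$.

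\begin{lem}\label{RCS}
Let $u,f\in C^\infty(M)$ and suppose that $\langle f,T^{-1}f\rangle<0$. Then
\begin{align*}
\langle u,Tu\rangle\geq\frac{\langle u,f\rangle^2}{\langle f,T^{-1}f\rangle}.
\end{align*}
\end{lem}
\begin{proof}
Let $y=T^{-1}f$, so that $\langle y,Ty\rangle<0$. Write $u=ty+z$ with $t=\langle u,f\rangle/\langle y,f\rangle$. Then $\langle z,Ty\rangle=0$. If $\langle z,Tz\rangle<0$, the form of $T$ would be negative definite on the plane spanned by $y$ and $z$. This is impossible, because every plane contains a nonzero function of mean zero. Hence $\langle u,Tu\rangle\geq t^2\langle y,Ty\rangle$, as claimed.
\end{proof}

\begin{pro}\label{Case1}
For every $0<u\in C^\infty(M)$ we have $\langle u,Tu\rangle\geq\lambda_0\|u\|^2_{L^{-n/\sigma}}$.
\end{pro}
\begin{proof}
For $0<f\in C^\infty(M)$, inequalities \eqref{energy} and \eqref{rHLS} give a reverse HLS inequality on $M$:
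\begin{align*}
\langle f,T^{-1}f\rangle\leq\langle f^*,\PS_{2\gamma}^{-1}f^*\rangle\leq\lambda_0^{-1}\|f\|^2_{L^{\frac{n}{n+\sigma}}}<0.
\end{align*}
Take $f=u^{-\frac{n+\sigma}{\sigma}}$ and put $A=\fint u^{-n/\sigma}$. Then $\langle u,f\rangle=A$ and $\|f\|_{L^{n/(n+\sigma)}}=A^{1+\sigma/n}$. By Lemma \ref{RCS},
\begin{align*}
\langle u,Tu\rangle\geq\lambda_0A^{-\frac{2\sigma}{n}}=\lambda_0\|u\|^2_{L^{-n/\sigma}}.\tag*{\qedhere}
\end{align*}
\end{proof}

\subsection{Second case: $\gamma=\frac n2$}

\begin{pro}\label{Case2}
For every $u\in C^\infty(M)$ we have $\log\fint e^{u-\bar u}\leq\frac{1}{2\,n!\,\beta^2}\langle u,P_nu\rangle$.
\end{pro}
\begin{proof}
Let $\rho=e^u/\fint e^u$ and $S=\fint\rho\log\rho=\fint\rho^*\log\rho^*$. Let $w$ and $v$ be the solutions with mean zero of $P_nw=\rho-1$ and $\PS_nv=\rho^*-1$. Then $\langle\rho^*,v\rangle=\langle v,\PS_nv\rangle$. Jensen's inequality and \eqref{BO} give
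\begin{align*}
n!\,\langle\rho^*,v\rangle\leq S+\log\fint e^{n!\,v}\leq S+\frac{n!}{2}\langle v,\PS_nv\rangle.
\end{align*}
Together with \eqref{energy}, this yields $S\geq\frac{n!}{2}\langle v,\PS_nv\rangle\geq\frac{n!\,\beta^2}{2}\langle w,P_nw\rangle$. Since $P_n\geq0$, we conclude that
\begin{align*}
\log\fint e^{u-\bar u}=\langle\rho-1,u\rangle-S\leq\langle P_nw,u\rangle-\frac{n!\,\beta^2}{2}\langle w,P_nw\rangle\leq\frac{\langle u,P_nu\rangle}{2\,n!\,\beta^2}.\tag*{\qedhere}
\end{align*}
\end{proof}

\medskip
\textbf{Proof of Theorem \ref{Sobolev}:} We have $\frac{2n}{n-2\gamma}=-\frac n\sigma$ and
\begin{align*}
\langle u,P_{2\gamma}u\rangle-\langle u,Tu\rangle=(1-\beta^{-2})\langle u-\bar u,P_{2\gamma}(u-\bar u)\rangle.
\end{align*}
So for smooth $u$ the two inequalities are Propositions \ref{Case1} and \ref{Case2}. The general case follows by approximation, using $H^\gamma(M)\subset C^0(M)$ in (1) and Fatou's lemma in (2). If $M\neq\S^n$, then $\beta>1$, and the remainder terms vanish only for constant $u$. \qed

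\section{Obata type theorems}\label{Sec4}

We write both equations of Theorem \ref{Liouville} in the form
\begin{align*}
P_{2\gamma}w=f,\qquad f=F(w),
\end{align*}
with a strictly increasing function $F$. For \eqref{eq1} we take $w=-u$ and $F(t)=|\lambda_0|(-t)^{-q}$, $t<0$. For \eqref{eq2} we take $F(t)=\Lambda(e^{nt}-1)$. In both cases $f^*=F(w^*)$.

Let $v$ be the solution of \eqref{sym}, and set
\begin{align}\label{eta}
\eta=v-w^*=(v-\beta^2w^*)+(\beta^2-1)w^*.
\end{align}
By Proposition \ref{Key}, $\eta$ is a Lipschitz monotone function with mean zero. In particular, $\nabla x\cdot\nabla\eta\geq0$, and this function vanishes a.e. only if $\eta\equiv0$. Our aim is to show that $\eta\equiv0$.

\subsection{First case: $\gamma\in\left(\frac n2,\frac n2+1\right)$}

\begin{pro}\label{Rig1}
If $u$ solves \eqref{eq1}, then $\eta\equiv0$. If in addition $q<\frac{n+2\gamma}{2\gamma-n}$, then $u$ is constant.
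\end{pro}
\begin{proof}
Lemma \ref{KWlem} gives $\langle f^*,\K v\rangle=0$. Since $v=w^*+\eta$, this reads
\begin{align}\label{three terms}
\fint f^*\,\K w^*+\fint f^*\,\nabla x\cdot\nabla\eta+\sigma\fint f^*x\eta=0.
\end{align}
We claim that all three terms are nonnegative.

Let $\mathcal F$ be a primitive of $F$, and let $G(t)=n\mathcal F(t)+\sigma tF(t)$. By \eqref{ibp}, the first term equals $\fint xG(w^*)$. Since $tF'(t)=-qF(t)$ and $\frac{n+2\gamma}{2\gamma-n}=\frac{n+\sigma}{\sigma}$, we have
\begin{align*}
G'=(n+\sigma-\sigma q)F\geq0.
\end{align*}
By Chebyshev's inequality the first term is nonnegative. It is positive if $q<\frac{n+\sigma}{\sigma}$ and $w$ is not constant.

The second term is nonnegative because $f^*>0$, and it vanishes only if $\eta\equiv0$.

For the third term, note that the positive monotone function $f^*$ is a positive superposition of the functions $1_{C_s}$, $0<s\leq1$. Both $[x]$ and $[\eta]$ are concave and vanish at $0$ and $1$. Hence Chebyshev's inequality on $C_s$ gives
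\begin{align*}
\fint 1_{C_s}\,x\eta\geq\frac1s\,[x](s)\,[\eta](s)\geq0.
\end{align*}
This proves the claim. So all three terms in \eqref{three terms} vanish, and the proposition follows.
\end{proof}

\subsection{Second case: $\gamma=\frac n2$}

\begin{pro}\label{Rig2}
If $w$ solves \eqref{eq2}, then $\eta\equiv0$. If in addition $\Lambda<(n-1)!$, then $w$ is constant.
\end{pro}
\begin{proof}
Let $\rho=e^{nw^*}$, so that $\PS_nv=\Lambda(\rho-1)$. Since $\PS_nx=n!\,x$, we have $n!\fint xv=\Lambda\fint x\rho$. By Lemma \ref{KWlem} and \eqref{ibp},
\begin{align*}
\fint\rho\,\nabla x\cdot\nabla v=\fint\nabla x\cdot\nabla v=n\fint xv=\frac{\Lambda}{(n-1)!}\fint x\rho.
\end{align*}
On the other hand, \eqref{ibp} gives
\begin{align*}
\fint\rho\,\nabla x\cdot\nabla w^*=\frac1n\fint\nabla x\cdot\nabla\rho=\fint x\rho.
\end{align*}
Subtracting, we obtain
\begin{align*}
\fint\rho\,\nabla x\cdot\nabla\eta+\Big(1-\frac{\Lambda}{(n-1)!}\Big)\fint x\rho=0.
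\end{align*}
The first term is nonnegative and vanishes only if $\eta\equiv0$. By Chebyshev's inequality, $\fint x\rho$ is nonnegative and vanishes only if $w$ is constant. The proposition follows.
\end{proof}

\subsection{Proof of Theorems \ref{Liouville} and \ref{Obata}}

\textbf{Proof of Theorem \ref{Liouville}:} The only constant solutions are $u\equiv1$ and $w\equiv0$. By Propositions \ref{Rig1} and \ref{Rig2}, we may assume that $q=\frac{n+2\gamma}{2\gamma-n}$ or $\Lambda=(n-1)!$, respectively, and we know that $\eta\equiv0$.

\textbf{Step 1:} Suppose that $M\neq\S^n$, so that $\beta>1$. Then \eqref{eta} expresses $0$ as a sum of two monotone functions. Both must be constant, and hence $w$ is constant.

\textbf{Step 2:} Suppose that $M=\S^n$. We first normalize the center of mass. For a conformal transformation $\varphi$, set
\begin{align*}
w_\varphi=J_\varphi^{-\frac\sigma n}\,w\circ\varphi\quad\text{if }\sigma>0,\qquad w_\varphi=w\circ\varphi+\frac1n\log J_\varphi\quad\text{if }\sigma=0.
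\end{align*}
By \eqref{cov}, $w_\varphi$ solves the same equation as $w$. We have $J_\varphi^{1/n}(\xi)=(1-|z|^2)/|\xi-z|^2$ for some $z\in\R^{n+1}$ with $|z|<1$, and $|z|\to1$ as $\varphi$ leaves every compact set. Recall that $\max w<0$ if $\sigma>0$. Therefore, in both cases, $\fint w_\varphi\to-\infty$ as $|z|\to1$, and $\fint w_\varphi$ attains its maximum at some $\varphi$. We differentiate along the flow of $\nabla\xi_i$ and use \eqref{ibp} with $\xi_i$ in place of $x$. This gives
\begin{align}\label{center}
(n+\sigma)\fint\xi_i\,w_\varphi=0,\qquad i=1,\dots,n+1.
\end{align}
It suffices to show that $w_\varphi$ is constant, so we replace $w$ by $w_\varphi$.

\textbf{Step 3:} Propositions \ref{Rig1} and \ref{Rig2} apply to the new solution and give $v=w^*$. Since $f=F(w)$, it follows that
\begin{align}\label{equality}
\langle f,w-\bar w\rangle=\langle f^*,w^*-\bar w\rangle=\langle f^*,v-\bar v\rangle.
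\end{align}
On functions of mean zero, $\PS_{2\gamma}^{-1}$ is the integral operator with kernel
\begin{align*}
k(\xi,\zeta)=-c|\xi-\zeta|^{2\sigma}\quad\text{if }\sigma>0,\qquad k(\xi,\zeta)=-c\log|\xi-\zeta|\quad\text{if }\sigma=0,
\end{align*}
where $c>0$ (see \cite{Beckner,GYZ}). This kernel is a strictly decreasing function of the distance. Adding constants to $f$ or to $k$ changes both sides of the Riesz rearrangement inequality
\begin{align*}
\fint\!\!\fint k(\xi,\zeta)f(\xi)f(\zeta)\leq\fint\!\!\fint k(\xi,\zeta)f^*(\xi)f^*(\zeta)
\end{align*}
by the same amount, so \eqref{equality} says that it is an equality. For a strictly decreasing kernel, this happens only if $f$ is a rotation of $f^*$ (see \cite{BS} and \cite[Chapter 7]{Baernstein}). Hence $w$ is a nondecreasing function of $\xi\cdot e$ for some unit vector $e$. By \eqref{center} and Chebyshev's inequality, $w$ is constant. Undoing the conformal transformation, we obtain the solutions listed in the theorem. \qed

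\medskip
\textbf{Proof of Theorem \ref{Obata}:} After scaling, we may assume that $\Ric=(n-1)g$. By \eqref{product}, the GJMS operator is then the operator $P_{2\gamma}$ with $\gamma=k$. Let $Q$ be the constant value of $Q^{\hat g}_{2k}$.

If $n$ is even, write $\hat g=e^{2w}g$. By \eqref{Qcrit}, $P_nw+(n-1)!=Qe^{nw}$, and integration over $M$ shows that $Q>0$. After adding a constant to $w$, we obtain \eqref{eq2} with $\Lambda=(n-1)!$.

If $n$ is odd, write $\hat g=u^{-4}g$. By \eqref{Qnoncrit}, $P_{n+1}u=-\frac12Qu^{-(2n+1)}$. Since $\fint P_{n+1}u=\lambda_0\bar u<0$, we again have $Q>0$. After multiplying $u$ by a positive constant, we obtain \eqref{eq1} with $\gamma=\frac{n+1}{2}$ and $q=2n+1=\frac{n+2\gamma}{2\gamma-n}$.

In both cases, Theorem \ref{Liouville} shows that either $\hat g=cg$, or $M=\S^n$ and $\hat g=cJ_\varphi^{2/n}g=c\varphi^*g$. \qed

\end{document}
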